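\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bCP}{\overline{\mathbb{CP}^2}}
\newcommand{\cS}{\mathcal S_0^2}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\End}{End}

\title{Khovanov homology and infinite families of exotic knot traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an analysis-free proof, based on Khovanov homology, that infinitely many knots have homeomorphic but pairwise non-diffeomorphic $0$-traces. Ren and Willis treated pairs of traces, and Nakamura found an infinite family using gauge theory. Our family comes from a dichotomy for annulus twists. If the annulus is unknotted with at least two full twists, and the band is arbitrary but sufficiently twisted in the same direction, then either the twist is induced by a symmetry of the $0$-surgery or it produces infinitely many smooth structures. The bound of two twists is sharp. The obstruction is a loop of links that acts with infinite order on Khovanov homology. It survives connected sum with every closed $4$-manifold whose empty skein is nonzero.
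\end{abstract}

\maketitle

\section{Introduction}

For a knot $K\subset S^3$, let $X_n(K)$ be its $n$-trace, the union of $B^4$ and an $n$-framed $2$-handle attached along $K$. Akbulut \cite{Akb} used Donaldson invariants to find two traces that are \emph{exotic}, that is, homeomorphic but not diffeomorphic. Ren and Willis \cite{RW} distinguished the same two manifolds with the Khovanov skein lasagna module $\cS$ of Morrison--Walker--Wedrich \cite{MWW}, and so removed analysis from the detection of compact orientable exotic $4$-manifolds. Nahm then shortened the proof \cite{Nah2} and found exotic pairs of Mazur manifolds with Khovanov homology \cite{Nah1}. Further exotic pairs of traces were detected with Heegaard Floer homology by Hom--Wan \cite{HW}. Homotopy $4$-spheres detected by skein lasagna modules have also been announced (see \cite{AP} for an account); we make no use of them.

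All of the Khovanov-theoretic results on traces just cited concern pairs. Gauge theory gives more. Akbulut--Yasui \cite{AY} found infinite exotic families with $b_2=2$, and Nakamura \cite{Nak} found an infinite family of exotic $0$-traces by interpreting Osoinach's annulus twist \cite{Oso} as a torus surgery. Our main theorem shows that Khovanov homology detects infinite families too.

Call a closed connected $4$-manifold $M$ \emph{admissible} if the empty skein is nonzero in $\cS(M;\Q)$. Admissible manifolds are closed under connected sum, and they include $S^4$, $\bCP$ and $S^1\times S^3$ \cite{MN,MWW23}.

\begin{Thm}\label{thm:main}
There are knots $K_1,K_2,\dots$ whose $0$-traces are all homeomorphic, such that Khovanov homology shows that no two of these traces are diffeomorphic. More generally, for every admissible $M$ the manifolds $X_0(K_i)\#M$ are pairwise non-diffeomorphic.
\end{Thm}

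The existence of an infinite exotic family of $0$-traces is Nakamura's theorem. What is new in Theorem~\ref{thm:main} is the detection by Khovanov homology and the statement about connected sums. The theorem is a special case of Theorem~\ref{thm:dichotomy} below, which treats every band and gives the exact range of annuli for which the phenomenon occurs.

The genus bound of \cite{RW} cannot prove Theorem~\ref{thm:main}, because in all our traces the generator of $H_2$ is represented by a torus. Instead we glue a fixed cobordism, containing a fixed surface, to each trace, and compare the classes of this surface in the resulting skein lasagna modules. This strategy is due to Nahm \cite{Nah1}, who applied it to pairs of disks.

\textbf{Convention.} \textit{Manifolds are smooth, compact and oriented, and diffeomorphisms preserve orientation unless we say otherwise. Link homologies and skein lasagna modules have coefficients in $\Q$.}

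\subsection{A dichotomy for annulus twists}\label{sec:setup}
Give $T^3=\partial(T^2\times D^2)$ coordinates $(x,y,z)\in(\R/\Z)^3$, where $z$ parametrizes $\partial D^2$. Put
\[
c=\{y=z=\tfrac12\},\qquad F=\{y=0\},\qquad T=\{z=0\}.
\]
Let $N_f$ be $T^2\times D^2$ with a $2$-handle attached along the circle $c$, with framing $f$ relative to the constant framing, and let $Z_f=\partial N_f$. Let
\[
\varphi(x,y,z)=(x+\beta(z),y,z),
\]
where $\beta$ increases from $0$ to $1$ in a short interval around $z=0$ and is constant modulo $1$ elsewhere. Thus $\varphi$ is a Dehn twist along the torus $T$. Both $T$ and $F$ miss $c$, so we may regard them as tori in $Z_f$, and $\varphi$ as a diffeomorphism of $Z_f$.

For a framed link $C\subset Z_f$ and $k\in\Z$, define
\[
W_k=N_f\cup(\text{$2$-handles along }\varphi^k(C)).
\]
The map $\varphi^k$ identifies $\partial W_k$ with a fixed $3$-manifold $Y$, the surgery on $Z_f$ along $C$. The $W_k$ differ by logarithmic transforms of multiplicity one on the torus $T^2\times\{0\}$.

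A \emph{band} is a knot $C\subset Z_f$ that meets $F$ transversely in one point and has algebraic intersection number zero with $T$. (The second condition is only a normalization; see Remark~\ref{rmk:normalize}.) For a band, $W_k$ is a $0$-trace. In classical language the knot is a band sum of the two boundary circles of an unknotted annulus with $f$ full twists, and passing from $W_k$ to $W_{k+1}$ is an annulus twist; compare \cite{Nak}. We will not need this description.

\begin{Thm}\label{thm:dichotomy}
Let $C\subset Z_f$ be a framed band. Then each $W_k$ is the $0$-trace of a knot, and $W_j$ is homeomorphic to $W_k$ whenever $j\equiv k\pmod 2$.
\begin{enumerate}[(1)]
\item If $|f|\le1$, the $W_k$ represent at most two diffeomorphism types.
\item If $f\le-2$ and the framing of $C$ is sufficiently negative, exactly one of the following holds.
\begin{enumerate}[(a)]
\item $C$ can be isotoped off $T$ in $Z_f$, and all the $W_k$ are diffeomorphic.
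\item There is an integer $d$ such that, for every admissible $M$, each diffeomorphism type occurs at most $d$ times among the manifolds $W_k\#M$, $k\in\Z$.
\end{enumerate}
\item For every $f\le-2$ there are bands that cannot be isotoped off $T$.
\end{enumerate}
\end{Thm}

Reversing orientations gives the same dichotomy for $f\ge2$ and sufficiently positive framings, with $-M$ admissible. For $f=\pm1$, part (1) is a theorem of Abe--Jong--Omae--Takeuchi \cite{AJOT}.

\subsection{Detecting the twist relative to the boundary}
The $4$-dimensional content of Theorem~\ref{thm:dichotomy} is the following statement, which is not limited to bands.

\begin{Thm}\label{thm:relative}
Let $f\le-2$, and let $C\subset Z_f$ be a link each of whose components has algebraic intersection number zero with $T$. If the framings on $C$ are sufficiently negative, $M$ is admissible and $j\ne k$, then no diffeomorphism $W_j\#M\to W_k\#M$ restricts to the identity of $Y$.
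\end{Thm}

Torus twists of infinite order were detected with Seiberg--Witten theory by Gompf \cite{Gom}. The idea of passing from a relative to an absolute statement by destroying the symmetries of the boundary is due to Akbulut--Ruberman \cite{AR}.

\subsection{A monodromy of infinite order}
Let $B_1\cup B_2\cup B_3$ be the Borromean rings, and let $J$ be obtained by tying a small left-handed trefoil in $B_1$. Sliding the trefoil $k$ times around $B_1$ is a loop of links. Its trace is a cobordism $S_k\subset S^3\times I$ from $J$ to itself. Write $KhR_2$ for the $\mathfrak{gl}_2$ Khovanov--Rozansky homology.

\begin{Thm}\label{thm:monodromy}
For $j\ne k$, the automorphisms $KhR_2(S_j)$ and $KhR_2(S_k)$ of $KhR_2(J)$ are not proportional.
\end{Thm}

The proof is a short calculation by hand. It uses the dot-sliding homotopies of Hedden--Ni \cite{HN} and Batson--Seed \cite{BS}, and evaluates them on an explicit cycle in the manner of Hayden--Sundberg \cite{HS}. The study of such monodromies goes back to Jacobsson \cite{Jac}; see also \cite{CFNT}.

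\subsection{Proof of Theorem~\ref{thm:main}}
Take $f=-2$ and a band as in Theorem~\ref{thm:dichotomy}(3), framed so that alternative (2b) holds. For even integers $j,k$, write $j\sim k$ if $W_j\#M\cong W_k\#M$ for some admissible $M$. Connected sums of admissible manifolds are admissible. So $\sim$ is an equivalence relation, and any finite part of an equivalence class is realized by a single $M$. Hence each class has at most $d$ elements, and there are infinitely many classes. One $W_k$ from each class gives the required family.

Each member of this family is orientation-reversingly diffeomorphic to at most one member. After passing to a subsequence, the traces themselves are therefore distinct even as unoriented manifolds.\qed

\subsection{What remains open}
One would like Theorem~\ref{thm:main} for every framing $n$, in particular for the framing $-1$ of \cite{RW}. We do not obtain this. Our construction uses a torus of square zero that generates $H_2$, which forces $n=0$. Also, our argument uses the boundary in an essential way. In contrast with \cite[Theorem~1.1]{RW}, we do not show that the interiors are distinct, or that the modules $\cS(X_0(K_i))$ are non-isomorphic.

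\subsection{Organization of the paper}
Section~\ref{sec:lasagna} shows that the Khovanov map of a cobordism can be recovered, up to a scalar, after blowing up. Section~\ref{sec:monodromy} proves Theorem~\ref{thm:monodromy} and can be read independently. Section~\ref{sec:relative} combines the two to prove Theorem~\ref{thm:relative}. Section~\ref{sec:traces} proves Theorem~\ref{thm:dichotomy}, using handle cancellation, Boyer's extension of Freedman's theorem, and the topology of Haken manifolds.

\section{Skein lasagna modules and blow-ups}\label{sec:lasagna}

We use the conventions of \cite[Section~2]{RW}. The homology $KhR_2(L)$ is a regrading of the Khovanov homology $Kh(-L)$ of the mirror image, and cobordism maps correspond up to sign \cite[Section~2.3]{RW}.

A properly embedded oriented surface $\Sigma$ in a $4$-manifold $X$, possibly dotted and with framed boundary $L$, defines a class $[\Sigma]\in\cS(X;L)$ of quantum degree
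\[
-\chi(\Sigma)-[\Sigma]^2+2\,\#\{\text{dots}\}.
\]
The surface need not be framed \cite[Section~2.4]{RW}. A diffeomorphism that is the identity on the boundary induces a bigraded automorphism of $\cS(X;L)$ and respects these classes.

Put $A=S^3\times I$, and let $P=A\#Q$ with $Q$ closed and connected. We need three known facts.

\begin{enumerate}[(F1)]
\item \emph{Connected sums} \cite[Theorem~1.4, Corollary~7.3]{MN}, \cite[Section~6.11]{RW}. Juxtaposition of skeins identifies the module of a connected sum with the tensor product of the modules of the summands. In particular, $\cS(P)\cong\cS(Q)$ and
\[
\cS(P;-J\sqcup J)\cong\cS(P)\otimes KhR_2(-J)\otimes KhR_2(J)\cong\cS(P)\otimes\End(KhR_2(J)).
\]
The last two factors of the middle term are represented by fillings in arbitrarily thin collars of $\partial P$. The disjoint union of a skein $e$ in the punctured $Q$ and a cobordism $S\subset A$ corresponds to $e\otimes KhR_2(S)$.
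\item \emph{Neck cutting} \cite[Lemma~7.2]{MN}. A compressible neck equals, up to signs, the sum of the two skeins obtained by compressing it and placing a dot on one of the two sides.
\item \emph{The module of $\bCP$} \cite[Proposition~1.14, Section~6.9]{RW}. The empty skein and the dotted exceptional sphere $\dot E$ are both nonzero in $\cS(\bCP)$. They generate the groups in bidegrees $(0,0)$ and $(0,1)$ of their homology classes.
\end{enumerate}

Blowing up a point on a surface replaces the surface by its connected sum with the exceptional sphere $E$. We call the result the proper transform. The next lemma is a version of an argument of Nahm \cite[Section~3]{Nah1} for several blow-ups and an additional summand.

\begin{Lem}\label{lem:blowup}
Let $S,S'\subset A$ be framed cobordisms from $J$ to $J$, let $M$ be admissible, and let $P=A\#r\bCP\#M$. Let $\tilde S,\tilde S'\subset P$ be proper transforms of $S,S'$, where for each surface exactly $a$ of the $r$ blown-up points lie on it. Suppose that a diffeomorphism $\Psi$ of $P$ is the identity near $\partial P$ and carries $\tilde S$ to $\tilde S'$. Then $KhR_2(S')$ is a nonzero multiple of $KhR_2(S)$.
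\end{Lem}

\begin{proof}
Let $p_1,\dots,p_a\in S$ be the blown-up points. Cut the $a$ necks that join $S$ to the exceptional spheres $E_1,\dots,E_a$. By (F1) and (F2),
\[
[\tilde S]=\sum_{H\subset\{1,\dots,a\}}\pm\,e_H\otimes KhR_2(S\text{ with dots at }p_i,\ i\in H),
\]
where $e_H\in\cS(P)$ is the union of the spheres $E_i$ with dots on those with $i\notin H$. The sphere $E_i$ has quantum degree $-1$ and $\dot E_i$ has quantum degree $1$. So $e_H$ has quantum degree $a-2|H|$.

The component of $[\tilde S]$ whose first tensor factor has quantum degree $a$ is therefore $\pm e_\emptyset\otimes KhR_2(S)$. The class $e_\emptyset$ is a tensor product of dotted exceptional spheres and of empty skeins in the other summands. It is nonzero by (F3) and the admissibility of $M$. In the same way, the corresponding component of $[\tilde S']$ is $\pm e'_\emptyset\otimes KhR_2(S')$ with $e'_\emptyset\ne0$.

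Since $\Psi$ is the identity on a collar of $\partial P$, it acts on $\cS(P)\otimes\End(KhR_2(J))$ as $\Psi_*\otimes\mathrm{id}$, where $\Psi_*$ is a bigraded automorphism of $\cS(P)$. Hence
\[
\Psi_*(e_\emptyset)\otimes KhR_2(S)=\pm\, e'_\emptyset\otimes KhR_2(S').
\]
Both first factors are nonzero, and the lemma follows.
\end{proof}

\section{Sliding a trefoil around the Borromean rings}\label{sec:monodromy}

In this section we prove Theorem~\ref{thm:monodromy}. We pass to the mirror image and compute in ordinary Khovanov homology. So we slide a right-handed trefoil along one component of the Borromean rings.

We work in Bar-Natan's category of dotted cobordisms \cite{BN}, over $\Q$ and with $X^2=0$. The complex of a tangle $\Theta$ is written $\br\Theta$, and $X_p$ denotes a dot at a point $p$. Overall grading shifts are suppressed. We use that cobordism maps are local: an isotopy supported in a disk of the diagram induces a homotopy equivalence of tangle complexes, extended by the identity outside the disk \cite[Sections~5 and~8]{BN}.

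For a chain endomorphism $G$ of a complex $(\mathcal C,d)$, let $\Cone(G)=\mathcal C\oplus\mathcal C$ with differential
\[
(u,v)\mapsto(du,\,Gu-dv).
\]
Rescaling $v$ identifies $\Cone(G)$ with the cone of any nonzero multiple of $G$. If $dH+Hd=G'-G$, then
\begin{equation}\label{eq:cone}
(u,v)\mapsto(u,\,v+Hu)
\end{equation}
is an isomorphism of complexes $\Cone(G)\to\Cone(G')$.

\subsection{Passing one crossing}
Let $\tau$ be the right-handed trefoil as a $(1,1)$-tangle, and let $I_m$ be the trivial tangle on $m$ strands. The standard computation for $2$-strand torus links \cite[Section~6.2]{Kho} gives
\[
\br\tau\simeq I_1\oplus\bigl(I_1\xrightarrow{2X}I_1\bigr),
\]
with the three terms in homological degrees $0$, $2$ and $3$. Fix such an equivalence. If $\tau$ is tied into a tangle $\Theta$ at a point $p$, the complex of the result becomes
\begin{equation}\label{eq:split}
\br\Theta\oplus\Cone(\epsilon X_p\colon\br\Theta\to\br\Theta),
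\end{equation}
where we may take either sign $\epsilon=\pm1$.

Let $\chi$ be a tangle with one crossing, and let $p,p'$ be the two ends of one of its strands. The differential $d$ of $\br\chi$ is a saddle. Let $h$ be the reverse saddle, from the $1$-resolution to the $0$-resolution. In both resolutions $p$ and $p'$ lie on different arcs, so neck cutting gives
\begin{equation}\label{eq:slide}
dh+hd=X_p+X_{p'}.
\end{equation}

\begin{Lem}\label{lem:crossing}
The map induced by sliding $\tau$ from $p$ to $p'$, over or under the other strand of $\chi$, is homotopic to
\[
\lambda\,\mathrm{id}\oplus\mu\, g\colon\ \br\chi\oplus\Cone(\epsilon X_p)\longrightarrow\br\chi\oplus\Cone(-\epsilon X_{p'})
\]
for some $\lambda,\mu\in\Q^\times$, where $g(u,v)=(u,\,v-\epsilon hu)$.
\end{Lem}

\begin{proof}
By \eqref{eq:cone} and \eqref{eq:slide}, $g$ is an isomorphism. Composing the induced map with the inverse of $\mathrm{id}\oplus g$ gives a homotopy automorphism of $\br\chi\oplus\Cone(\epsilon X_p)$ of bidegree $(0,0)$. It suffices to show that every such automorphism is a scalar on each summand, with no terms between the summands.

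Composing with the inverse crossing, on the side that contains $p'$, is an equivalence of homotopy categories. It takes the two summands to $I_2$ and $(I_2\xrightarrow{\epsilon X_p}I_2)$. Their direct sum has a single copy of $I_2$ in each of the homological degrees $0$, $2$ and $3$. An endomorphism of $I_2$ of quantum degree zero is a scalar. So a chain map of bidegree $(0,0)$ consists of three scalars, and the last two are equal because $X_p\ne0$. The scalars are nonzero for an equivalence, since neither summand is contractible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:monodromy}}
Draw the Borromean rings in their alternating diagram with six crossings, and let $\mathcal C$ be the Khovanov complex of this diagram. The component $B_1$ has no self-crossings. It runs through edges $e_0,e_1,e_2,e_3,e_4=e_0$, where $e_{i-1}$ and $e_i$ meet at a crossing $\chi_i$.

When $\tau$ lies on $e_i$, we use \eqref{eq:split} to write the complex as $\mathcal C\oplus\Cone((-1)^iX_{e_i})$. The slide consists of planar isotopies and one passage through each $\chi_i$. Apply Lemma~\ref{lem:crossing} four times. We find that the monodromy preserves the two summands of $\mathcal C\oplus\Cone(X_{e_0})$, and that it acts on the second one as
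\[
\mu\,(1+\nu),\qquad \nu(u,v)=(0,\xi u),\qquad \xi=\sum_{i=1}^4(-1)^ih_i,
\]
for some $\mu\in\Q^\times$. Here $h_i$ vanishes on the states in which $\chi_i$ has its $0$-resolution. On the other states it is, up to sign, the saddle that changes the resolution of $\chi_i$ from $1$ to $0$.

Since $\nu^2=0$, the cobordism $S_k$ acts on the homology of the cone as $\pm\mu^k(1+k\nu)$. These maps are pairwise non-proportional provided that $\nu$ is nonzero on homology. We now check this.

The diagram has eight triangular faces, four of each checkerboard color. Hence its all-$0$ state has four circles, and each pair of circles is joined by exactly one crossing. Let $w\in\mathcal C$ be this state with every circle labeled $X$. Let $u\in\mathcal C$ be the state in which only $\chi_1$ has its $1$-resolution, with all three circles labeled $X$.

No other crossing joins the same two circles as $\chi_1$. So every edge of the cube leaving the state of $u$ is a merge, and $du=0$. Also $X_{e_0}u=0$. Thus $(u,0)$ is a cycle in $\Cone(X_{e_0})$. The map $h_1$ splits a circle labeled $X$, so $h_1u=\pm w$, while $h_iu=0$ for $i\ne1$. Therefore
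\[
\nu(u,0)=(0,\pm w).
\]

Suppose that $(0,w)$ is the boundary of a homogeneous element $(u',v')$. Since $w$ lies in the lowest homological degree of $\mathcal C$, we have $v'=0$. So $du'=0$ and $X_{e_0}u'=w$. By degree,
\[
u'=a_1w_1+\dots+a_4w_4,\qquad a_i\in\Q,
\]
where $w_i$ is the all-$0$ state with label $1$ on the $i$th circle and $X$ on the others. The component of $du'$ at the crossing joining circles $i$ and $j$ is $\pm(a_i+a_j)$ times a generator. So $a_i+a_j=0$ for all $i\ne j$, which forces every $a_i$ to vanish. This contradicts $X_{e_0}u'=w$. Hence $\nu$ is nonzero on homology.\qed

\section{Logarithmic transforms}\label{sec:relative}

In this section we prove Theorem~\ref{thm:relative}. Isotope $C$ off the surgery solid torus, so that $c\cup C$ is a link in $T^3$. Let $V$ be $T^3\times I$ with $2$-handles attached along $c\cup C$. Since $\varphi$ is the identity near $c$,
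\[
W_k=(T^2\times D^2)\cup_{\varphi^k}V.
\]
The plan is to embed $T^2\times D^2$ in $A=S^3\times I$ so that $\varphi$ becomes the monodromy of Section~\ref{sec:monodromy}, and then to embed $V$ after blowing up.

\subsection{The twist as a monodromy}
Let $U=(\R/\Z)\times D^2$ be a tubular neighborhood of $B_1$ that contains the trefoil summand, parametrized with the $0$-framing. Let $\rho_s$ be translation by $s$ in the first factor. The loop $s\mapsto\rho_s(J\cap U)\cup B_2\cup B_3$ slides the trefoil around $B_1$.

Let $T^2\times[0,1]$ be a thin collar of $\partial U=T^2\times\{0\}$ outside $U$, disjoint from $J$. On $T^2$ we take $x$ to be the longitudinal coordinate and $y$ the meridional one. Put
\[
N=T^2\times[0,1]\times[\tfrac13,\tfrac23]\subset S^3\times I,\qquad A^\circ=A\setminus\operatorname{int}N.
\]
The product cobordism $S_0=J\times I$ lies in $A^\circ$.

Identify $N$ with $T^2\times D^2$ by parametrizing the boundary of the square $[0,1]\times[\frac13,\frac23]$ by $z$. We arrange that the support of $\varphi$ lies in the face $\partial U\times[\frac13,\frac23]$, that $z$ increases with the time coordinate $t\in I$ on this face, and that $c$ lies in the top face $t=\frac23$. We choose the sign of $y$ so that the identification preserves orientation.

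\begin{Lem}\label{lem:twist}
The pair $(N\cup_{\varphi^k}A^\circ,\,S_0)$ is diffeomorphic to $(A,S_k)$, by a diffeomorphism that is the identity near $\partial A$.
\end{Lem}

\begin{proof}
On $[\frac13,\frac23]$ regard $\beta$ as a function of $t$ that increases from $0$ to $1$. Define a diffeomorphism $G_k$ of $A^\circ$ by
\[
G_k(p,t)=(\rho_{k\beta(t)}(p),t)\qquad\text{for }(p,t)\in U\times[\tfrac13,\tfrac23],
\]
and by the identity elsewhere. The set $U\times[\frac13,\frac23]$ meets the closure of the rest of $A^\circ$ only at $t=\frac13$ and $t=\frac23$, where the formula gives $\rho_0=\rho_k=\mathrm{id}$. So $G_k$ is well defined. It restricts to $\varphi^k$ on $\partial N$ and carries $S_0$ to $S_k$. Together with the identity of $N$, it gives the required diffeomorphism.
\end{proof}

\subsection{Embedding the handles}

\begin{Lem}\label{lem:embed}
Suppose $f\le-2$ and the framings on $C$ are sufficiently negative. Then there is a blow-up $\tilde A^\circ$ of $A^\circ$ at finitely many interior points that contains $V$, with $T^3\times\{0\}\subset V$ equal to $\partial N$, and with $V$ disjoint from $\partial A$ and from the proper transform $\tilde S_0$.
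\end{Lem}

\begin{proof}
The curve $c$ is a $0$-framed longitude of $B_1$ in $S^3\times\{\frac23\}$. In the Borromean rings, $B_1$ bounds a disk that meets $B_2\cup B_3$ transversely in two points. Use this disk to span $c$, and push its interior into $t>\frac23$. We obtain a disk $\Delta\subset A^\circ$ that induces the framing $0$ on $c$ and meets $S_0$ transversely in exactly two points.

Blow up these two points, and then $|f|-2$ further points of $\Delta$. The proper transform $\tilde\Delta$ is disjoint from the proper transform of $S_0$, and it induces the framing $f$ on $c$. Each exceptional sphere meets $\tilde\Delta$ transversely in one point. Let $E$ be one of them.

Each component $C_i$ of $C$ has winding number zero in the $z$-direction. So it is homotopic in $T^3$ into the top face of $N$, and is null-homotopic in $A^\circ$. Choose generically immersed disks $D_i\subset A^\circ$ bounded by the $C_i$ and avoiding the blown-up points. Remove each intersection of $D_i$ with $\tilde\Delta$ by tubing $D_i$, along an arc in $\tilde\Delta$, into a generic push-off of $E$. The $D_i$ are now immersed disks disjoint from $\tilde\Delta$.

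Blow up their double points, their intersections with each other, and their intersections with the proper transform of $S_0$. The disks become embedded, pairwise disjoint, and disjoint from the surface. They induce certain framings on the $C_i$. Each additional blow-up at a generic point of $D_i$ lowers the framing of $C_i$ by one and changes nothing else. So we can realize all sufficiently negative framings. A regular neighborhood of the union of $\partial N$ and all the disks is then a copy of $V$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:relative}}
Let $\tilde A^\circ$ be as in Lemma~\ref{lem:embed}, and let $V'$ be the closure of $\tilde A^\circ\setminus V$. It contains $\tilde S_0$ and $\partial A$, and it does not depend on $k$. We have
\[
(W_k\#M)\cup_YV'=(N\cup_{\varphi^k}\tilde A^\circ)\#M.
\]
All blow-ups were made in $A^\circ$. So Lemma~\ref{lem:twist} identifies the right side with $P=A\#r\bCP\#M$, by a diffeomorphism that is the identity near $\partial A$ and carries $\tilde S_0$ to a proper transform $\tilde S_k$ of $S_k$. The number of blown-up points on the surface is the same for all $k$.

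A diffeomorphism $W_j\#M\to W_k\#M$ that restricts to the identity of $Y$ extends by the identity over $V'$. The result is a diffeomorphism $(P,\tilde S_j)\to(P,\tilde S_k)$ that is the identity near $\partial P$. By Lemma~\ref{lem:blowup}, the maps $KhR_2(S_j)$ and $KhR_2(S_k)$ are proportional. Theorem~\ref{thm:monodromy} gives $j=k$.\qed

\section{Knot traces}\label{sec:traces}

In this section we prove Theorem~\ref{thm:dichotomy}. From now on $C$ is a framed band. Since $F$ misses $c$, we may isotope $C$ into $T^3\setminus c$ keeping its single intersection with $F$.

\subsection{Handle cancellation and homeomorphism type}

\begin{Prop}\label{prop:trace}
Each $W_k$ is the $0$-trace of a knot.
\end{Prop}

\begin{proof}
Remove from $T^2$ a small open disk centered at $(0,0)$, leaving a surface $T^\circ$. Then $T^\circ\times D^2$ is a $4$-ball with two $1$-handles, and $T^2\times D^2$ is obtained from it by adding one $2$-handle. The belt spheres of the $1$-handles are
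\[
\Sigma_x=\partial\bigl((\{x=0\}\cap T^\circ)\times D^2\bigr),\qquad \Sigma_y=\partial\bigl((\{y=0\}\cap T^\circ)\times D^2\bigr).
\]
A curve in $T^\circ\times\partial D^2$ meets $\Sigma_y$ exactly where it meets $F$.

The map $\varphi$ preserves $F$, so $\varphi^k(C)$ meets $F$ once. After a small perturbation, and for a small enough disk, both $c$ and $\varphi^k(C)$ lie in $T^\circ\times\partial D^2$. The curve $c$ meets $\Sigma_x$ once and misses $\Sigma_y$. Slide the other two $2$-handles over $c$ until they miss $\Sigma_x$, and cancel $c$ with that $1$-handle. These slides take place near $\Sigma_x\cup c$, away from $\Sigma_y$. So the handle on $\varphi^k(C)$ still meets $\Sigma_y$ once, and it cancels the second $1$-handle. Only a $0$-handle and one $2$-handle remain.

The classes of $c$ and $\varphi^k(C)$ form a basis of $H_1(T^2\times D^2)$. Hence $H_2(W_k)$ is generated by $T^2\times\{0\}$, which has square zero. The remaining handle therefore has framing $0$.
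\end{proof}

We use Boyer's theorem \cite[Theorem~0.7, Proposition~0.8]{Boy} in the form given in \cite[Theorem~3.7]{MP}. An orientation-preserving homeomorphism between the boundaries of two $0$-traces extends to a homeomorphism of the traces if and only if the closed manifold obtained by gluing the traces along it has even intersection form.

\begin{Prop}\label{prop:homeo}
$W_k$ is homeomorphic to $W_{k+2}$.
\end{Prop}

\begin{proof}
Being a $0$-trace, $W_k=(T^2\times D^2)\cup_{\varphi^k}V$ has a unique spin structure. Let $\mathfrak s$ be its restriction to $V$.

The map $\varphi^2$ is isotopic to a linear automorphism of $T^3$ that is congruent to the identity modulo $2$. Linear automorphisms fix the translation-invariant spin structure, and $\varphi^2$ acts trivially on $H^1(T^3;\Z/2)$. So $\varphi^2$ fixes every spin structure on $T^3$, and $\mathfrak s$ extends over $W_{k+2}$ as well. Thus $W_k\cup_Y-W_{k+2}$ is spin, and Boyer's theorem applies.
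\end{proof}

\begin{Rmk}\label{rmk:normalize}
Suppose that a knot $C$ meets $F$ once but winds $b$ times in the $z$-direction, oriented so that it winds once in the $y$-direction. Rotating the $D^2$ factor by the angle $-2\pi by$ preserves $F$ and the isotopy class of the framed curve $c$, and turns $C$ into a band. Up to isotopy, this change of coordinates multiplies $\varphi$ by a power of $(x,y,z)\mapsto(x+y,y,z)$, which extends over $N_f$. So it does not change the manifolds $W_k$.
\end{Rmk}

\subsection{Annuli with at most one twist}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(1)]
It suffices to show that $\varphi^2$ is isotopic to the identity of $Z_f$, for then $W_k\cong W_{k+2}$.

Let $f=\pm1$. Then $Z_f$ is a torus bundle over the $y$-circle with fiber $F$, and its monodromy is a Dehn twist along an $x$-circle. Up to isotopy, $\varphi$ applies this monodromy or its inverse to every fiber. The suspension flow isotopes such a map to the identity.

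Let $f=0$. Then $Z_0=\#^2(S^1\times S^2)$. Its fundamental group is that of the $(y,z)$-torus with one point removed, and $\varphi$ acts trivially on it. By Laudenbach's theorem \cite{Lau}, $\varphi$ is isotopic to a product of commuting sphere twists, each of order at most two.
\end{proof}

\subsection{Diffeomorphisms of the boundary}
Now let $f\le-2$. Projection to the $(y,z)$-torus makes $Z=Z_f$ a Seifert fibered space. Its base $\mathcal O$ is a torus with one cone point, of order $|f|$, at $(\frac12,\frac12)$. This orbifold is hyperbolic, so $Z$ is irreducible and contains no horizontal torus.

A \emph{Dehn twist} along a torus $R$ in a $3$-manifold is a diffeomorphism supported in a collar $R\times I$ and given there by a loop of translations of $R$. We use three classical theorems.

\begin{enumerate}[(T1)]
\item (Waldhausen \cite{Wal}) In an irreducible Seifert fibered space, every two-sided incompressible torus is isotopic to a vertical or a horizontal one.
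\item (Hatcher \cite{Hat}) If $E$ is irreducible and $\partial E$ is a torus, only finitely many slopes are boundary slopes of essential surfaces in $E$. Consequently, for all but finitely many slopes, the Dehn filling of $E$ is irreducible and each incompressible torus in it can be isotoped into $E$.
\item (Johannson \cite[Corollary~27.6]{Joh}) In the mapping class group of a closed Haken $3$-manifold, the Dehn twists along incompressible tori generate a subgroup of finite index.
\end{enumerate}

\begin{Lem}\label{lem:extend}
Suppose that $C$ cannot be isotoped off $T$ in $Z$. For all but finitely many framings of $C$, the manifold $Y$ is Haken, and every Dehn twist along an incompressible torus in $Y$ extends to a diffeomorphism of $W_k\#M$, for every $k$ and every closed $M$.
\end{Lem}

\begin{proof}
Let $E$ be the exterior of $C$ in $Z$. The knot $C$ meets $F$ once, so it does not lie in a ball, and $E$ is irreducible. Exclude the finitely many slopes in (T2). Then $Y$ is irreducible. Since $b_1(Y)=1$, it is Haken.

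Let $g$ be a Dehn twist along an incompressible torus $R\subset Y$. By (T2) we may assume that $g$ is supported in $E$. So we can also view $R$ as a torus in $Z\setminus C$, and $g$ as a diffeomorphism of $Z$ that is the identity near $C$.

We claim that $R$ is compressible in $Z$. If not, then by (T1) it is isotopic to the preimage of a simple closed curve in $\mathcal O$. A separating curve bounds a disk containing at most one cone point, and its preimage is compressible. So the curve is nonseparating, and it is determined up to isotopy in $\mathcal O$ by its slope. The projection of $C$ is homologous to the $y$-circle, and $R\cdot C=0$. Hence the slope is that of the $y$-circle, and $R$ is isotopic to $T$. As $R$ misses $C$, this contradicts the hypothesis.

Since $Z$ is irreducible, the compressible torus $R$ bounds a solid torus or lies in a ball. In the first case, the torus action on the solid torus isotopes $g$ to the identity of $Z$. In the second case, Cerf's theorem \cite{Cer} does so.

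Finally, write
\[
W_k\#M=(N_f\#M)\cup_{\varphi^k}\bigl(Z\times I\cup(\text{$2$-handle along }C)\bigr).
\]
Extend $g$ by the identity on the $2$-handle, by the isotopy just found on $Z\times I$, and by the identity on $N_f\#M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(2)]
If $C$ can be isotoped off $T$, then it can be isotoped off the support of $\varphi$. So $\varphi^k(C)$ is isotopic to $C$ as a framed knot, and all the $W_k$ are diffeomorphic. In particular (b) fails.

Otherwise, take the framing of $C$ negative enough that both Theorem~\ref{thm:relative} and Lemma~\ref{lem:extend} apply. Let $\mathcal D$ be the subgroup of the mapping class group of $Y$ generated by Dehn twists along incompressible tori. It is normal, and it has finite index $d$ by (T3).

Fix an admissible $M$ and an integer $j$. For each $k$ with $W_k\#M\cong W_j\#M$, choose a diffeomorphism $\psi_k\colon W_j\#M\to W_k\#M$. Suppose that the restrictions of $\psi_k$ and $\psi_l$ to $Y$ lie in the same coset of $\mathcal D$. Then $\psi_l\psi_k^{-1}$ restricts to an element of $\mathcal D$. By Lemma~\ref{lem:extend}, we can correct it to a diffeomorphism $W_k\#M\to W_l\#M$ that is the identity on $Y$. Theorem~\ref{thm:relative} gives $k=l$. So there are at most $d$ such integers $k$, which is (b).
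\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(3)]
Let $\tilde{\mathcal O}=(\R/\Z)\times\R$ be the cover of $\mathcal O$ that unwraps $z$. Its cone points are $p_i=(\frac12,i+\frac12)$ for $i\in\Z$, each of order $|f|$. For a loop $\ell$ that misses the cone points, let $w_i(\ell)\in\Z/f$ be its algebraic intersection number with the vertical ray going up from $p_i$. This is the value on $\ell$ of a homomorphism from the orbifold fundamental group of $\tilde{\mathcal O}$ to $\Z/f$. We choose signs so that a circle $\{z=\text{const}\}$ above $p_i$, oriented by $y$, has $w_i=1$.

Suppose that a band can be isotoped off $T$. Then each lift $\ell$ of its projection is homotopic in $\tilde{\mathcal O}$ into a strip $j<z<j+1$, around which it winds once. Hence there is an integer $j$ with
\begin{equation}\label{eq:layer}
w_i(\ell)=1\ \text{ for all }i<j,\qquad w_i(\ell)=0\ \text{ for all }i>j.
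\end{equation}

Now start with the circle $\{z=0\}$ in $\tilde{\mathcal O}$. Push a finger upward on the left of $p_0$, and then to the right across $p_1$, staying away from the line $\{y=0\}$. The resulting loop $\ell$ passes below $p_0$ and above $p_1$, so
\[
w_0(\ell)=0,\qquad w_1(\ell)=1.
\]
Since $|f|\ge2$, the values $0$ and $1$ differ in $\Z/f$. In \eqref{eq:layer} the first equation would force $j\le0$, and the second would force $j\ge1$. So \eqref{eq:layer} fails for every $j$.

Project $\ell$ to $\mathcal O$, and lift it generically in the $x$-direction to a knot $C\subset T^3\setminus c$. This knot meets $F$ once and has winding number zero in the $z$-direction. So it is a band that cannot be isotoped off $T$.
\end{proof}

Together with Propositions~\ref{prop:trace} and~\ref{prop:homeo}, this completes the proof of Theorem~\ref{thm:dichotomy}, and with it that of Theorem~\ref{thm:main}.

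\begin{Ex}
Theorem~\ref{thm:relative} has content in case (2a) as well. Let $C$ be a $y$-circle in the top face of $N$, closer to $U$ than $c$ is. It bounds a meridian disk of $B_1$, which misses $\Delta$ and meets $S_0$ once. So Lemma~\ref{lem:embed} holds for every framing $m\le-1$ on $C$.

The manifold $W_0$ is the $0$-trace of a positive genus one two-bridge knot. For $(f,m)=(-2,-1)$ this is the knot $-5_2$ of \cite[Theorem~1.1]{RW}. Since $C$ misses $T$, the twist $\varphi$ is a diffeomorphism of the $0$-surgery. Khovanov homology thus shows that no nonzero power of $\varphi$ extends smoothly over $X_0(-5_2)$, although $\varphi^2$ extends as a homeomorphism.
\end{Ex}

\end{document}
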